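# Robustly transitive attractors with singularities of different indices

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension $n\ge4$ we build a $C^1$ open set of vector fields having a transitive, and even topologically mixing, attractor with hyperbolic singularities of every stable index from $2$ to $n-1$. Earlier examples with different indices were shown to be robustly chain transitive. Ours are unfoldings of a robustly transitive attractor containing whole tori of singularities. Thus robust transitivity does not force the singularities to be hyperbolic, and singularities can be born and die inside a robustly transitive attractor.

## 1. Introduction

The equations
$$(\dot x,\dot y,\dot z)=\big(10(y-x),\ 28x-y-xz,\ xy-\tfrac83z\big)$$
of Lorenz [Lo] have an attractor in which regular orbits accumulate on a singularity. This was understood first on the geometric models of Afraimovich, Bykov and Shil'nikov [ABS] and of Guckenheimer and Williams [GW], and was proved for the equations by Tucker [Tu]. The attractor is not hyperbolic, yet it is *robustly transitive*: the attractor of every nearby flow has a dense orbit.

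In dimension three this property is very restrictive. Morales, Pacifico and Pujals [MPP] showed that a $C^1$ robustly transitive set with singularities is a singular hyperbolic attractor or repeller. Its singularities are all hyperbolic, and their stable manifolds have a common dimension, called the *index*.

In higher dimension, Bonatti, Pumariño and Viana [BPV] found robustly transitive attractors whose singularity has an unstable manifold of any dimension. Li, Gan and Wen [LGW], Zhu, Gan and Wen [ZGW], and Metzger and Morales [MM] recovered much of the three-dimensional picture under extra hypotheses, chiefly that all nearby periodic orbits have the same index. The resulting structure is called sectional hyperbolicity. For robust transitivity without it, see the recent work of Arbieto, Britto, Morales and Rego [ABMR].

The closest result to ours is due to Bonatti, Li and Yang [BLY]. They built, in dimension four, a robustly *chain transitive* attractor with singularities of two different indices. Bonatti and da Luz [BdL, dL] later found robust chain recurrence classes with this feature among star flows. Chain transitivity involves only pseudo-orbits and does not provide a dense orbit. To our knowledge the following question has remained open.

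> Can a robustly transitive attractor contain singularities of different indices? Must its singularities even be hyperbolic?

We answer it with the two-sided Lorenz attractor of Barros, Bonatti and Pacifico [BBP]. In their model, orbits reach the singularity from both sides of its strong stable manifold. The cross-section is an annulus, and each branch of the return map goes once around it and closes up at a cusp. The quotient dynamics therefore lives on a circle and has no boundary. We multiply a flow of this kind by a torus, so that each singularity becomes a torus of singularities. We then let the circle factors take turns in being expanded.

**Theorem A.** *Let $M$ be a closed manifold of dimension $n\ge4$. There are a $C^\infty$ vector field $X_0$, a compact region $U$ and a $C^1$ neighbourhood $\mathcal O$ of $X_0$ with the following properties.*

1. *For every $Y\in\mathcal O$, the region $U$ is attracting, and its maximal invariant set $\Lambda_Y$ is a transitive attractor and a homoclinic class.*
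2. *The singularities of $X_0$ in $\Lambda_{X_0}$ form $2(n-2)$ disjoint tori of dimension $n-3$.*

Theorem A puts no condition on how the tori are unfolded. This freedom lets us prescribe the singularities.

**Theorem B.** *Let $s_1,\dots,s_m\in\{2,\dots,n-1\}$ be a list, possibly empty, with as many even as odd entries. There is a non-empty open subset of $\mathcal O$ in which $\Lambda_Y$ contains exactly $m$ singularities, all hyperbolic, with indices $s_1,\dots,s_m$.*

Repetitions are allowed, so all the indices $2,\dots,n-1$ can occur in one attractor. Dimension four is optimal by [MPP]. The range of indices is optimal among attractors with a strong stable direction (Remark 5.3). The parity condition comes from the Euler characteristic of the torus, and we do not claim that it is necessary in general.

The singularities also improve transitivity to mixing.

**Theorem C.** *If $Y\in\mathcal O$ has a hyperbolic singularity in $U$, then $\Lambda_Y$ is topologically mixing.*

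The main difficulty is the following. After a perturbation, an orbit may stay near a torus for an arbitrarily long time and be contracted along it by an arbitrarily large factor. Unstable discs are then cut and crushed. We show that long stays are rare by comparing volume growth with the number of branches. This kind of counting comes from Bonatti and Viana [BV] and Alves, Bonatti and Viana [ABV]. It works here because, as observed in [BBP], the expansion on the circle can be taken as close as we wish to the number of branches. No distortion estimate is needed, so the proof applies to all $C^1$ perturbations.

Section 2 fixes the terminology. Section 3 constructs $X_0$ and describes its perturbations. Theorem A is proved in Section 4, Theorem B in Section 5 and Theorem C in Section 6.

## 2. Preliminaries

### 2.1. Basic topological notions

We write $Y^t$ for the flow of $Y$, and $\mathbb T=\mathbb R/\mathbb Z$. A compact set $U$ is an *attracting region* if $Y^t(U)\subset\operatorname{int}U$ for all large $t$. This condition is open in $Y$. The maximal invariant set in $U$ is then $\Lambda_Y=\bigcap_{t\ge0}Y^t(U)$, and it contains every singularity in $U$.

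The set $\Lambda_Y$ is *transitive* if, for any two non-empty relatively open subsets $A_1,A_2$, we have $Y^t(A_1)\cap A_2\neq\emptyset$ for some arbitrarily large $t$. By Baire's theorem it then contains a dense forward orbit. It is *topologically mixing* if the intersection is non-empty for all large $t$.

For $D\subset U$ we put
$$\omega(D)=\bigcap_{T>0}\overline{\bigcup_{t\ge T}Y^t(D)}.$$
This is a compact invariant subset of $\Lambda_Y$. The *homoclinic class* of a hyperbolic periodic orbit is the closure of the transverse intersections of its stable and unstable manifolds.

### 2.2. Strong stable foliations

We use the following standard form of the stable manifold theorem; see [HPS] and, for neighbourhoods of attracting sets, [AM].

Suppose that, near an attracting region, the flow of $X$ preserves a foliation by curves with tangent bundle $E^s$. Suppose that $E^s$ is uniformly contracted along forward orbits, at an exponential rate stronger than that of any vector of $TM/E^s$. Then every $Y$ that is $C^1$ close to $X$ has an invariant *strong stable foliation* $W^{ss}$ near that region. Compact parts of its leaves vary continuously in the $C^1$ topology with the point and with $Y$. Points at bounded distance in a leaf approach each other at a uniform exponential rate.

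## 3. An open set of partially hyperbolic flows

Throughout the paper,
$$k=n-2\ge2,\qquad \lambda=3^{1/(2k)},\qquad \kappa=\frac1{100k}.$$
Note that $\lambda e^{-32\kappa}>1$.

### 3.1. A surface flow and its transition map

A pair of pants carries a gradient-like vector field with one saddle, entering through one boundary circle and leaving through the other two. The stable separatrices cut the entrance into two arcs. Each arc flows onto an exit circle minus a point. This is the flow of [BBP] with its strong stable direction collapsed.

Glue an exit of one such flow to the entrance of another, without creating a saddle connection. We obtain a sphere with four holes $W$ and a smooth vector field $Z$ on it. The field enters through a circle $C_0$ and leaves through circles $C_1,C_2,C_3$. We use three exits instead of two only to simplify the embedding in §3.3.

We regard $W$ as a subset of $\mathbb R^2$, and arrange that near each of the two saddles, in translated Euclidean coordinates,
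$$Z(u,v)=(-u,\,2v).$$
Extend $Z$ to $\mathbb R^2$ with compact support, and put $\ell=\sup\|DZ\|\ge2$.

The stable separatrices cut $C_0$ into four arcs. With a suitable numbering, and a suitable identification of $C_0$ with $\mathbb T$, they are
$$I_1=(0,\tfrac13),\quad I_2=(\tfrac13,\tfrac12),\quad I_3=(\tfrac12,\tfrac56),\quad I_4=(\tfrac56,1),$$
and the transition map $g$ of $Z$ acts as follows. It sends $I_1$ onto $C_1$ minus a point and $I_3$ onto $C_3$ minus a point. It sends $I_2$ and $I_4$ onto the two components of $C_2$ minus two points. We call the omitted points *cusps*.

**Lemma 3.1.** *There are diffeomorphisms $\psi_j:C_j\to\mathbb T$ such that the map $F$, equal to $\psi_j\circ g$ on $g^{-1}(C_j)$, satisfies*
$$\inf|F'|>3e^{-\kappa},\qquad F(I_1)=\mathbb T\setminus\{0\},\qquad F(I_3)=\mathbb T\setminus\{\tfrac12\},$$
*and sends $I_2,I_4$ onto $(0,\frac12),(\frac12,1)$ in some order. These properties survive if any $\psi_j$ is replaced by $-\psi_j$.*

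*Proof.* The passage near a saddle has the form $v\mapsto \mathrm{const}\cdot|v|^{1/2}$. Hence $|(g^{-1})'|$ extends continuously, by zero, to the cusps. Its integral over $g(I_i)$ is $|I_i|$.

We can therefore choose on each exit a smooth density that is strictly larger than $3e^{-\kappa}|(g^{-1})'|$ and has mass $3|I_i|$ on $g(I_i)$. Each exit has total mass one. Integrating the densities, and placing the cusps at $0$ and $\frac12$ as required, gives the maps $\psi_j$. The last assertion is clear. ∎

Define, wherever it makes sense,
$$f:\mathbb T^k\to\mathbb T^k,\qquad f(x_1,\dots,x_k)=(x_2,\dots,x_k,F(x_1)).$$
Then $f^k=F\times\dots\times F$. On $\mathbb T^k$ we use Lebesgue measure of total mass one and the norm $\|x\|=\max_i3^{-i/k}|x_i|$. Its balls are denoted by $B(x,\rho)$. The image of a set under $f^m$ means the image of those of its points where $f^m$ is defined.

**Lemma 3.2.**

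(a) *$\|Df\,\xi\|\ge\lambda^2e^{-\kappa}\|\xi\|$ for every vector $\xi$, and $\inf|\det Df|>3e^{-\kappa}$.*

(b) *For each $\rho>0$ there is $m_0$ such that $f^m(B(x,\rho))=\mathbb T^k$ for all $x$ and all $m\ge m_0$.*

(c) *$f^{2k}$ has a fixed point.*

*Proof.* Item (a) follows directly from the choice of the norm.

For (b), note that $F$ is expanding and that the endpoints of each $F(I_i)$ are endpoints of the partition. So the components of the domain of $F^{m+1}$ have exponentially small length, and $F^m$ maps each of them onto some $I_i$. Every $F(I_i)$ contains $I_1$ or $I_3$. Both $F(I_1)$ and $F(I_3)$ contain $I_1\cup I_3$, and $F(I_1\cup I_3)=\mathbb T$. Thus every arc covers $\mathbb T$ after a number of iterates bounded in terms of its length. Since $f^k$ is a product and $f$ is onto, (b) follows.

Finally, $F(I_1)\supset\overline{I_3}$ and $F(I_3)\supset\overline{I_1}$. So $F^2$ has a fixed point, which gives (c). ∎

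### 3.2. A geometric model for $X_0$

Put $N=W\times\mathbb T^{k-1}$, $Z_0=(Z,0)$ and $K=\ell+1$. The model is described by the following items.

1. There are $k$ disjoint copies of $N\times[-1,1]$, indexed by $i\in\mathbb Z/k\mathbb Z$ and called *cores*. In each of them
$$X_0(b,y)=(Z_0(b),\,-Ky).$$

2. The $i$-th core has the entrance $\Sigma_i=C_0\times\mathbb T^{k-1}\times[-1,1]=\mathbb T^k\times[-1,1]$. It has three exits $D_i^j=C_j\times\mathbb T^{k-1}\times[-1,1]$. We write $\Sigma=\bigcup_i\Sigma_i$.

3. Each exit $D_i^j$ is joined to $\Sigma_{i+1}$ by a flow box, called a *tube*. Orbits cross it in time one, and its transition map is
$$R_j(\theta,x_2,\dots,x_k,y)=\big(x_2,\dots,x_k,\psi_j(\theta),\ y_j\pm\eta y\big).$$
Here $\{y_1,y_2,y_3\}=\{-\frac12,0,\frac12\}$, and $\eta>0$ is small.

4. $U$ is the union of the cores and the tubes.

We carry out the construction with an interval slightly longer than $[-1,1]$, so that this description is valid near $U$.

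The set $U$ is forward invariant, and every orbit in it enters the interior of a core within a bounded time. Hence $U$ is an attracting region. The return map $\Sigma_i\to\Sigma_{i+1}$ acts on the factor $\mathbb T^k$ as $f$. The singularities in $U$ are the $2k$ tori $\{\text{saddle}\}\times\mathbb T^{k-1}\times\{0\}$. This is item 2 of Theorem A.

The flow preserves the vertical segments $\{b\}\times[-1,1]$. In a core it contracts them at the rate $K>\ell$. In a tube it contracts them by the factor $\eta$, while its action on the quotient does not depend on $\eta$. So §2.2 applies when $\eta$ is small.

### 3.3. The model can be constructed in any $n$-manifold

Let $A=\mathbb T\times\mathbb R$. We embed $W$ in $A\times[0,\frac12]$ by describing its level curves. Start with the circle $\mathbb T\times\{0\}$. A first saddle splits a small contractible circle from it. Stretch that circle once around $A$. A second saddle joins its two tips and turns it into two essential circles. We end with three parallel essential circles, which we place at the heights $y_j$.

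A tubular neighbourhood gives an embedding of $W\times[-1,1]$ with entrance $\mathbb T\times[-1,1]\times\{0\}$ and three thin exit annuli. In $A\times[\frac12,1]$, join these annuli to the top by disjoint tubes inducing the maps
$$(\theta,y)\mapsto(\psi_j(\theta),y_j\pm\eta y).$$
This is possible after replacing $\psi_j$ by $-\psi_j$ if necessary, because orientation preserving circle diffeomorphisms are isotopic to the identity.

Multiply this block by $\mathbb T^{k-1}$. Stack $k$ copies cyclically in $\mathbb T^k\times\mathbb R\times(\mathbb R/k\mathbb Z)$, using the $i$-th circle of $\mathbb T^k$ as the circle of $A$ in the $i$-th copy. In the coordinates of consecutive cores, the tubes then induce exactly the maps $R_j$.

The formula in item 1 extends slightly beyond the cores. Adjust the tubes near their ends so that they are flow boxes of this extension. Then define $X_0$ along each tube, choosing its speed so that the crossing time is one.

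The ambient manifold is diffeomorphic to $\mathbb T^{k+1}\times\mathbb R$. It embeds in $\mathbb R^{k+2}$ as a collar of a standard torus, and hence in a chart of $M$. Finally, extend $X_0$ to $M$ with a bump function.

### 3.4. The perturbations

We shall shrink the neighbourhood $\mathcal O$ finitely many times. For $Y\in\mathcal O$, the equations in a core are
$$\dot b=Z_0(b)+e_1(b,y),\qquad \dot y=-Ky+e_2(b,y),$$
with $e_1,e_2$ small in the $C^1$ topology. We extend $e_1,e_2$ to $\mathbb R^2\times\mathbb T^{k-1}\times[-1,1]$, keeping them $C^1$ small. The following properties hold when $\mathcal O$ is small enough.

**(P1) Itineraries.** Every orbit in $U$ reaches a core within a bounded time. It can leave the core only through an exit. It then reaches the interior of the next entrance, by a map $C^1$ close to $R_j$. We denote the resulting partially defined return map by $P:\Sigma\to\Sigma$.

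**(P2) Boxes.** For a small fixed $r>0$, consider around each singular torus the *box*
$$Q=\{|u|\le r,\ |v|\le r\}\times\mathbb T^{k-1}\times[-1,1].$$
Orbits enter $Q$ through $|u|=r$ or $|y|=1$, and leave it through $|v|=r$. During a passage through a core, an orbit visits at most one box, at most once, and spends a bounded time outside it. This holds for $X_0$ because $Z$ is gradient-like with no saddle connection. It persists by compactness.

**(P3) Cones.** Let $(\Delta b,\Delta y)$ be the difference of two orbits in a core, computed in the universal cover of the torus. Fix $c>0$. Then the cone $|\Delta y|\le c|\Delta b|$ is forward invariant. The cone $|\Delta b|\le c|\Delta y|$ is backward invariant, and in it $|\Delta y|$ grows exponentially in the past. Both facts follow from $K>\ell$ and the mean value inequality. We use them for finitely many values of $c$.

In a box, with $\theta\in\mathbb T^{k-1}$, the unperturbed equations are
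$$(\dot u,\dot v,\dot\theta,\dot y)=(-u,2v,0,-Ky).$$
So there the cone $|\Delta v|+|\Delta\theta|\le|\Delta u|+|\Delta y|$ is also backward invariant, and in it $|\Delta u|+|\Delta y|$ grows exponentially in the past.

**(P4) Stable curves.** For $z\in\Sigma_i$, project the strong stable leaf of $z$ to $\Sigma_i$ along short orbit segments. This gives a curve $\gamma^s_z$ through $z$, joining $y=-1$ to $y=1$. By §2.2, these curves are uniformly $C^1$ close to vertical segments.

## 4. Topological dynamics: the attractor is transitive

### 4.1. Iterating unstable discs

An *unstable disc* is the graph $\Gamma\subset\Sigma_i$ of a $C^1$, $1$-Lipschitz function $O\to[-1,1]$. The *base* $O$ is a non-empty open subset of $\mathbb T^k$, not necessarily connected.

**Lemma 4.1.** *There is a constant $K_1$, independent of $\eta$, such that the following holds if $\eta$ and then $\mathcal O$ are small enough. Let $Y\in\mathcal O$, and let $\Gamma$ be an unstable disc.*

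(a) *The union $S$ of the orbit segments in the core that start on $\Gamma$ is the graph of a $C^1$, $K_1$-Lipschitz function over a relatively open subset of $N$.*

(b) *The points of $\Gamma$ that leave through the $j$-th exit, if there are any, are sent by $P$ onto an unstable disc $\Gamma_j$.*

*Proof.* We first show that any two points of $S$ satisfy $|\Delta y|\le K_1|\Delta b|$. Flow both backwards until one of them lies on $\Gamma$. By (P3), it suffices to treat the points $(b',y')\in\Gamma$ and $(b,y)=Y^t(b_0,y_0)$, where $(b_0,y_0)\in\Gamma$ and $t\ge0$.

Fix a small $t_1>0$. If $t\ge t_1$, then $b$ is at a definite distance from the entrance, while $|y-y'|\le2$. If $t\le t_1$, transversality gives $t\le C|b-b'|$. Hence $|b_0-b'|\le C|b-b'|$, and
$$|y-y'|\le Ct+C|b_0-b'|\le C|b-b'|.$$
These constants do not involve $\eta$, and they determine $K_1$.

The set $S$ is a $C^1$ immersed hypersurface, and its tangent vectors satisfy the same inequality. So its projection to $N$ is an injective local diffeomorphism. This proves (a).

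The trace of $S$ on an exit is a $K_1$-Lipschitz graph. The map $R_j$ sends it to a graph with Lipschitz constant at most $C\eta K_1$. Fix $\eta$ so that this is less than $\frac12$. Then any map sufficiently $C^1$ close to $R_j$ sends it to an unstable disc. ∎

Iterating, $\Gamma$ has at most $3^m$ *descendants* of generation $m$. Each is an unstable disc contained in $P^m(\Gamma)$.

Let $O_j\subset O$ be the open set of points whose lift to $\Gamma$ leaves through the $j$-th exit. The map $P$ induces a local diffeomorphism
$$f_\Gamma:O_1\cup O_2\cup O_3\to\mathbb T^k.$$
It maps each $O_j$ bijectively onto the base of $\Gamma_j$. We denote by $\tau(x)$ the time spent in the core by the orbit of the lift of $x$.

### 4.2. Short and long passages

Given a threshold $\tau_0\ge1$, put
$$w(x)=\begin{cases}\tau(x)&\text{if }\tau(x)>\tau_0,\\ 0&\text{otherwise.}\end{cases}$$

**Lemma 4.2.** *There are $\tau_0\ge1$ and $\delta>0$ such that, after shrinking $\mathcal O$, every unstable disc $\Gamma$ with base $O$ has the following properties.*

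(a) *$f_\Gamma$ is defined at almost every point of $O$.*

(b) *$|\det Df_\Gamma(x)|\ge3e^{-\kappa}e^{w(x)/2}$.*

(c) *If $x\in O_j$, $\rho\le\delta$ and $B(x,\rho)\subset O$, then the base of $\Gamma_j$ contains the ball*
$$B\big(f_\Gamma(x),\ \lambda e^{-8w(x)}\rho\big).$$

*Proof.* Write $S$ as the graph of $\varphi$. The flow on $S$ projects to the flow of the $C^1$ vector field
$$Z'(b)=Z_0(b)+e_1(b,\varphi(b)).$$
Since $\|D\varphi\|\le K_1$, this field is $C^1$ close to $Z_0$, uniformly in $\Gamma$. In the boxes we thus have $\|DZ'\|\le3$ and $\operatorname{div}Z'\ge\frac34$. By (P2), the derivative $L_t$ of its flow satisfies
$$\|L_t^{\pm1}\|\le Ce^{3t},\qquad \det L_t\ge C^{-1}e^{3t/4}.\tag{4.1}$$

Let $E\subset O$ be the set of points that never leave the core. The flow box over $E$ between the times $t$ and $t+1$ embeds in $N$. By (4.1), its volume is at least $C^{-1}e^{3t/4}\operatorname{Leb}(E)$. Since $N$ has finite volume, $\operatorname{Leb}(E)=0$. This proves (a).

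The entrance and the exits are uniformly transverse to $Z'$. The maps induced by the tubes on the bases have bounded derivatives, and so do their inverses. Therefore (4.1) gives a constant $C_*\ge1$ such that
$$\|D\tau\|\le C_*e^{3\tau},\qquad \|Df_\Gamma^{-1}\|\le C_*e^{3\tau},\qquad |\det Df_\Gamma|\ge C_*^{-1}e^{3\tau/4}.\tag{4.2}$$
Choose $\tau_0$ with $e^{\tau_0/4}\ge3C_*$ and $e^{\tau_0}\ge C_*e^3$. Put $\delta=C_*^{-1}e^{-3(\tau_0+1)}$.

On passages of bounded duration, $f_\Gamma$ is $C^1$ close to $f$, uniformly in $\Gamma$. By Lemma 3.2(a), we may shrink $\mathcal O$ so that
$$\|Df_\Gamma^{-1}\|\le\lambda^{-1}\quad\text{and}\quad|\det Df_\Gamma|\ge3e^{-\kappa}\qquad\text{wherever }\tau\le\tau_0+1.\tag{4.3}$$
Now (b) follows from (4.3) if $\tau\le\tau_0$, and from (4.2) otherwise.

For (c), let $\bar\tau\ge\tau(x)$. Consider a ball around $x$ that is contained in $O$ and has radius at most $C_*^{-1}e^{-3(\bar\tau+1)}$. The domain of $f_\Gamma$ is open, and the sets $\{\tau\le\text{const}\}$ are closed in $O$. Integrating the first bound of (4.2) along radii shows that the ball lies in this domain, with $\tau\le\bar\tau+1$. Being connected, it lies in $O_j$.

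We also use that a local diffeomorphism on $B(x,\rho')$, whose derivative has inverse of norm at most $a^{-1}$, covers the ball of radius $a\rho'$ around the image of $x$. This follows by lifting radii.

If $\tau(x)\le\tau_0$, take $\bar\tau=\tau_0$. By (4.3), the image of $B(x,\rho)$ contains a ball of radius $\lambda\rho$.

If $\tau=\tau(x)>\tau_0$, take $\bar\tau=\tau$ and use the ball $B(x,\rho e^{-3\tau})$. By (4.2), its image contains a ball of radius
$$\rho e^{-3\tau}\,C_*^{-1}e^{-3(\tau+1)}\ge\rho e^{-7\tau}\ge\lambda e^{-8\tau}\rho.$$
In both cases the ball is centred at $f_\Gamma(x)$. ∎

### 4.3. Every unstable disc becomes large

**Proposition 4.3.** *Every unstable disc has a descendant whose base contains a ball of radius $\delta$.*

*Proof.* Let $O$ be the base of the disc. By Lemma 4.2(a), and since local diffeomorphisms preserve null sets, almost every $x\in O$ makes infinitely many passages. Let $w_0(x),w_1(x),\dots$ be the successive values of $w$, and put $w^{(m)}=w_0+\dots+w_{m-1}$.

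Fix one of the $3^m$ sequences of exits. On the set of points following it, the composition of the first $m$ induced maps is injective. Its image has measure at most one. By Lemma 4.2(b), its Jacobian is at least $3^me^{-\kappa m}e^{w^{(m)}/2}$. Summing over all sequences gives
$$\int_O3^me^{-\kappa m}e^{w^{(m)}/2}\,dx\le3^m .$$
Therefore
$$\operatorname{Leb}\{x\in O:\ w^{(m)}(x)\ge4\kappa m\}\le e^{-\kappa m}.$$
By the Borel–Cantelli lemma, there is $x\in O$ with $w^{(m)}(x)<4\kappa m$ for all large $m$.

Choose $\rho_0\le\delta$ with $B(x,\rho_0)\subset O$, and put
$$\rho_m=\rho_0\lambda^me^{-8w^{(m)}(x)}.$$
For large $m$ we have $\rho_m\ge\rho_0(\lambda e^{-32\kappa})^m$, which tends to infinity. Let $m$ be the first index with $\rho_m>\delta$. Applying Lemma 4.2(c) $m$ times along the orbit of $x$, we find a descendant whose base contains a ball of radius $\rho_m$. ∎

**Lemma 4.4.** *After shrinking $\mathcal O$, the following holds. If the base of $\Gamma$ contains a ball of radius $\delta$, then every stable curve $\gamma_z^s$, $z\in\Sigma$, meets a descendant of $\Gamma$.*

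*Proof.* Choose finitely many balls such that every ball of radius $\delta$ contains one of them. By Lemma 3.2(b), there is $m_0\ge1$ such that $f^m$ maps each of them onto $\mathbb T^k$ for $m\ge m_0$.

Fix one such ball $B$, and fix $m$ with $m_0\le m<m_0+k$. Every point of $\mathbb T^k$ has a preimage in $B$ near which $f^m$ is a diffeomorphism. By compactness, there are finitely many closed balls $B_a\subset B$ on which $f^m$ is an embedding, and open sets $V_a$ covering $\mathbb T^k$, such that
$$\overline{V_a}\subset f^m(\operatorname{int}B_a).$$

The passage times involved are bounded. So, for $Y$ close to $X_0$ and any unstable disc whose base contains $B$, the composition of the $m$ induced maps is $C^1$ close to $f^m$ on $B_a$. Hence each $V_a$ lies in the base of a descendant of generation $m$.

Let $\delta_1$ be a common Lebesgue number for these finitely many covers. By (P4), we may assume that the projection of every stable curve to $\mathbb T^k$ has diameter less than $\delta_1$. This projection then lies in some $V_a$. The curve joins $y=-1$ to $y=1$, so it meets the graph over $V_a$ by the intermediate value theorem. As $m$ takes $k$ consecutive values, this covers all the sections $\Sigma_i$. ∎

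### 4.4. Orbits coming from the boxes

Some orbits of $\Lambda_Y$ do not meet $\Sigma$ in the past; singularities are examples. We must show that they are accumulated by orbits that do. Here it matters that the entrance meets the stable set of each torus on both sides.

**Lemma 4.5.** *$\Lambda_Y\subset\overline{\bigcup_{t\ge0}Y^t(\Sigma)}$.*

*Proof.* Let $z\in\Lambda_Y$ be a point whose backward orbit misses $\Sigma$. By (P1) and (P2), that backward orbit eventually stays in one box $Q$. The set on the right is forward invariant, so we may assume that the whole backward orbit of $z=(u,v,\theta,y)$ lies in $Q$. Along it $|u|\le r/2$, since otherwise $|u|$ would increase in the past until the orbit left $Q$.

For small $s\ne0$, consider the vertical segment over $(u+s,v,\theta)$. Take the points whose backward orbit leaves the core through the face $y=1$ before reaching the entrance. They form an open subset of the segment, containing its upper end. The same holds for $y=-1$ and the lower end. These two sets are disjoint, so some point $z_s$ of the segment belongs to neither. The backward orbit of $z_s$ either reaches $\Sigma$ or stays in the core forever.

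The difference $z_s-z$ is non-zero and has $\Delta v=\Delta\theta=0$. By the last cone in (P3), the backward orbit of $z_s$ cannot stay in $Q$. It must leave through $|u|=r$, and then by (P2) it cannot stay in the core forever. So it reaches $\Sigma$.

It remains to show that $z_s\to z$ as $s\to0$. Otherwise a subsequence converges to a point $z'\neq z$ on the vertical through $z$. By (P3), the backward orbits of $z'$ and $z$ satisfy
$$|\Delta b|\le\tfrac r8|\Delta y|\le\tfrac r4$$
while both are in the core, and $|\Delta y|$ grows exponentially. So the backward orbit of $z'$ never reaches $|u|=r$, and it leaves $Q$ transversally through $|y|=1$. The same is true for all nearby points. This contradicts the choice of $z_s$. ∎

### 4.5. Transitivity

**Proposition 4.6.** *Let $Y\in\mathcal O$, and let $\Gamma$ be an unstable disc. Then every stable curve meets $Y^t(\Gamma)$ for some arbitrarily large $t$, and $\omega(\Gamma)=\Lambda_Y$.*

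*Proof.* The disc $\Gamma$ has descendants of every generation. Applying Proposition 4.3 and Lemma 4.4 to them gives the first assertion. By compactness, every stable curve then meets $\omega(\Gamma)$.

Since $\omega(\Gamma)$ is invariant, the strong stable leaf of each $z\in\Sigma$ meets it at a bounded distance from $z$. So there are $C,c>0$ such that $\Sigma$ is contained in
$$\mathcal S=\{z:\ d(Y^t(z),\omega(\Gamma))\le Ce^{-ct}\ \text{ for all }t\ge0\}.$$
This set is closed and forward invariant. By Lemma 4.5 it contains $\Lambda_Y$.

For $z\in\Lambda_Y$ and $t\ge0$ we have $Y^{-t}(z)\in\mathcal S$. Hence $d(z,\omega(\Gamma))\le Ce^{-ct}$. Letting $t\to\infty$ gives $z\in\omega(\Gamma)$. ∎

**Proof of Theorem A.** Item 2 was checked in §3.2.

By Lemma 3.2, the return map of $X_0$ has a hyperbolic periodic point in the interior of $\Sigma$. Its stable direction is vertical and its unstable dimension is $k$. Let $p$ be its continuation for $Y$, and let $W^s,W^u$ be the invariant manifolds of the orbit of $p$.

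The local unstable manifold $\Gamma_p$ of $p$ in $\Sigma$ is a limit of iterates of a horizontal disc. By Lemma 4.1 it is an unstable disc. It is contained in $\Lambda_Y$. Proposition 4.6 shows that its forward orbit is dense in $\Lambda_Y$.

Let $A_1,A_2$ be open sets meeting $\Lambda_Y$. There are an open piece $\Gamma\subset\Gamma_p$ and $t_1\ge0$ with $Y^{t_1}(\Gamma)\subset A_1\cap\Lambda_Y$. The piece $\Gamma$ is itself an unstable disc. So $Y^t(\Gamma)$ meets $A_2$ for some arbitrarily large $t$, and $\Lambda_Y$ is transitive.

Moreover, a descendant of $\Gamma$ meets $\gamma_p^s\subset W^s$. The intersection is transverse, because $\gamma^s_p$ is almost vertical. Hence $A_1$ contains a transverse homoclinic point, and $\Lambda_Y$ is the homoclinic class of $p$. ∎

## 5. Unfolding the tori of singularities

Number the singular tori of $X_0$ from $1$ to $2k$.

**Proposition 5.1.** *Let $\xi_1,\dots,\xi_{2k}$ be smooth vector fields on $\mathbb T^{n-3}$. For every small $\varepsilon>0$ there is a smooth $Y\in\mathcal O$ such that:*

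- *the $a$-th torus is invariant, lies in $\Lambda_Y$, and carries the vector field $\varepsilon\xi_a$;*
- *the singularities of $Y$ in $U$ are exactly the zeros of the $\xi_a$;*
- *a hyperbolic zero of $\xi_a$ of index $j$ is a hyperbolic singularity of $Y$ of index $j+2$.*

*Proof.* Let $\beta(u,v,y)$ be a bump function equal to one near the origin and supported in the interior of the box. In the $a$-th box, replace the equation $\dot\theta=0$ by
$$\dot\theta=\varepsilon\beta(u,v,y)\,\xi_a(\theta).$$
For small $\varepsilon$ the new field lies in $\mathcal O$. The equations for $u,v,y$ are unchanged. So the torus $u=v=y=0$ is invariant and contains all the singularities in the box. Being invariant and contained in $U$, it lies in $\Lambda_Y$.

At a singularity, the eigenvalues are $-K,-1,2$ together with those of $\varepsilon D\xi_a$. This gives the index. ∎

**Proof of Theorem B.** We need a vector field $\xi_1$ on $\mathbb T^{n-3}$ whose zeros are hyperbolic, with indices $s_i-2\in\{0,\dots,n-3\}$.

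If $n=4$, alternate sinks and sources on the circle.

If $n\ge5$, take a constant non-zero field outside a ball. Inside the ball, place linear fields with the required indices on small disjoint discs. Their Poincaré–Hopf indices $(-1)^{s_i}$ add up to zero. By Hopf's degree theorem, the field extends to the rest of the ball without further zeros.

Take $\xi_2,\dots,\xi_{2k}$ constant and non-zero, and apply Proposition 5.1. The resulting field has exactly the prescribed singularities in $U$. They are hyperbolic, so the same is true for all nearby fields. ∎

**Remark 5.2.** In dimension four, take $\xi_1(\theta)=\mu+\cos2\pi\theta$ with $\mu\in[0,2]$, and take the other $\xi_a$ constant and non-zero. For $\mu>1$ the attractor has no singularity. At $\mu=1$ it contains a saddle-node. For $\mu<1$ it contains singularities of indices $2$ and $3$. It is robustly transitive along the whole family.

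**Remark 5.3.** Let $\Lambda$ be a transitive attractor, not reduced to a point, with a dominated splitting $E^s\oplus E^{cu}$ in which $E^s\ne0$ is uniformly contracted. Let $\sigma\in\Lambda$ be a hyperbolic singularity. It is not a sink, and transitivity gives a regular point $z\in\Lambda\cap W^s(\sigma)$.

If $\sigma$ had index one, then $W^s(\sigma)$ would be a strong stable leaf, and the vector field at $z$ would lie in $E^s$. Its norm would then be unbounded along the backward orbit of $z$, which is impossible. So the index lies in $\{2,\dots,n-1\}$.

## 6. Topological mixing

The proof of Theorem C follows the usual alternative between mixing and the existence of a continuous phase; compare [AAB]. The idea that a singularity obstructs such a phase goes back to Luzzatto, Melbourne and Paccaut [LMP].

Keep the notation $p,W^s,W^u$ from the proof of Theorem A. Let $T$ be the period of $p$, and let $W^{uu}(p)$ be its strong unstable manifold. Define two phases with values in $\mathbb R/T\mathbb Z$ by
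$$a^u=t\ \text{ on }Y^t(W^{uu}(p)),\qquad a^s=t\ \text{ on }Y^t(W^{ss}(p)).$$

We use three consequences of Section 4.

- The manifold $W^u$ is transverse to the strong stable foliation, by Lemma 4.1 and (P4).
- The strong stable leaf of every point of $\Sigma$ meets $W^u$, by Proposition 4.6 applied to $\Gamma_p$.
- The set $W^s\cap\Sigma$ is dense in $\Sigma$, by Proposition 4.6 applied to small horizontal discs.

**Proof of Theorem C.** Put
$$L=\overline{W^{uu}(p)},\qquad H=\{t\in\mathbb R:\ Y^t(L)\subset L\}.$$
The set $H$ is a closed semigroup containing $T\mathbb Z$, so it is a closed subgroup of $\mathbb R$.

Let $z\in W^u\cap W^s$. By the inclination lemma, $Y^{a^u(z)}(W^{uu}(p))$ accumulates on all of $Y^{a^s(z)}(W^{uu}(p))$. Hence
$$a^s(z)-a^u(z)\in H.\tag{6.1}$$

Suppose that $H=h\mathbb Z$ with $h>0$. For $z\in\Sigma$, choose $z'\in W^{ss}(z)\cap W^u$ and put
$$\Phi(z)=a^u(z')\bmod h.$$
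By transversality, each choice of $z'$ extends continuously to nearby points of $\Sigma$. By (6.1), every choice gives the value $a^s\bmod h$ on the dense set $W^s\cap\Sigma$. So $\Phi$ is well defined and continuous. By construction,
$$\Phi(Y^t(z))=\Phi(z)+t\quad\text{whenever }z\text{ and }Y^t(z)\text{ lie in }\Sigma.\tag{6.2}$$

Let $\sigma\in U$ be a hyperbolic singularity of $Y$. It is close to a point of a singular torus of $X_0$. Consider the invariant manifold of $\sigma$ associated with the two eigenvalues near $-K$ and $-1$, and the one associated with the eigenvalue near $2$. On compact parts they are close to the corresponding manifolds of $X_0$. Those cross the interior of $\Sigma$ transversally. So there are points $z_0\in W^s(\sigma)$ and $z_1\in W^u(\sigma)$ in the interior of $\Sigma$.

By the Hartman–Grobman theorem, for every large $t$ there is an orbit segment of duration $t$ whose endpoints tend to $z_0$ and $z_1$ as $t\to\infty$. Project its endpoints to $\Sigma$ along the flow; this changes the duration by $o(1)$. By (6.2),
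$$\Phi(z_1)-\Phi(z_0)-t\longrightarrow0\quad\text{in }\mathbb R/h\mathbb Z$$
as the real variable $t$ tends to infinity. This is absurd, so $H=\mathbb R$.

It follows that $L=\overline{W^u}=\Lambda_Y$. Thus the strong unstable manifold of every point in the orbit of $p$ is dense in $\Lambda_Y$.

Let $A_1,A_2$ be open sets meeting $\Lambda_Y$. By compactness of the periodic orbit, there is $R$ such that the ball of radius $R$ in each of these strong unstable manifolds meets a fixed compact subset of $A_2$. The set $A_1$ contains a small strong unstable disc $\Delta\subset W^u$ through a transverse homoclinic point. By the inclination lemma, for every large $t$ the set $Y^t(\Delta)$ contains a disc arbitrarily close to one of those balls. Hence it meets $A_2$. ∎
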